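\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bc}{{\mathbf c}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\kb}{{\mathcal B}}
\newcommand{\kc}{{\mathcal C}}
\newcommand{\kd}{{\mathcal D}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\ks}{{\mathcal S}}
\newcommand{\kx}{{\mathcal X}}
\newcommand{\ky}{{\mathcal Y}}
\newcommand{\mm}{{\mathfrak m}}
\DeclareMathOperator{\Ext}{Ext}
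\DeclareMathOperator{\Pic}{Pic}
\newcommand{\HHom}{\mathop{\mathcal Hom}\nolimits}

\begin{document}
\def\contentsname{Summary}

\title[Deformations and smoothing of planar curves]{Deformations and smoothing
of non-reduced planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A {\em planar curve} is a projective scheme which is locally an effective
divisor on a smooth surface. Its components may have arbitrary multiplicities
and singularities. Those with smooth irreducible support are the primitive
multiple curves.

We determine all the irreducible components of the moduli stack of planar
curves, and its dimension at every point. Both are obtained by maximizing
$\sum D_m(D_m-K)/2$ over the ways of writing a curve as
$D_1+2D_2+3D_3+\cdots$. We give a necessary and sufficient numerical condition
for a planar curve to be smoothable together with all its small deformations,
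and a similar condition for deformations to reducible curves. For example,
every pluricanonical curve on a minimal surface of general type is smoothable.
We also prove that the stack of planar curves of given arithmetic genus is
connected.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\em planar curve} is a nonempty projective scheme $X$ over an algebraically
closed field $\kk$, covered by open subsets which are effective divisors on
smooth surfaces. It need not be reduced or connected, and it need not lie
globally on a smooth surface. We write
\[X\ =\ m_1C_1+\cdots+m_sC_s\ ,\]
where the $C_i$ are the irreducible components of $X_{red}$ and the $m_i$ are
their multiplicities. The component $C_i$ is {\em multiple} if $m_i\geq2$. The
{\em genus} of $X$ is $p=p(X)=1-\chi(\ko_X)$. The curves $nC$, with $C$ smooth
and irreducible, are the {\em primitive multiple curves} of B\u anic\u a and
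Forster \cite{BF}. For $n=2$ they are the {\em ribbons} of \cite{BE}.

Planar curves form an algebraic stack $\kp$. Near a reduced curve $\kp$ is
smooth of dimension $3p-3$, and smooth curves are dense. The subject of this
paper is the structure of $\kp$ at the non-reduced curves. It is governed by
the function
\[\nu(D)\ =\ \tfrac12\,D\cdot(D-K)\ ,\]
defined on the divisors $D=\sum k_iC_i$. If $X$ lies on a smooth surface, the
products are the usual ones and $K$ is the canonical class. For the general
case see \ref{inter}.

\subsection{Dimension and irreducible components}

We prove (theorem \ref{smooth}) that for every planar curve $X$ of genus $p$
\[\dim_X\kp\ =\ 3p-3\ +\ \max\Big\{\sum_{m\geq1}\nu(D_m)-\nu(X)\ ;\
X=\sum_{m\geq1}mD_m,\ D_m\geq0\Big\}\ .\]
There is no hypothesis on the multiplicities, on the singularities of
$X_{red}$ or on the characteristic.

If the $C_i$ are smooth and $X_{red}$ is nodal, the {\em type} of $X$ is the
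dual graph of $X_{red}$, labelled with the genera, the multiplicities, and the
self-intersections of the multiple components. We call a type {\em maximal} if
\[\sum_i\nu(C_i)\ \geq\ \sum_m\nu(D_m)\qquad\text{whenever}\quad
X=\sum_mmD_m,\quad D_m\geq0\ .\]
This is a finite set of inequalities. Our main result (theorem \ref{comp}) is
that {\em the irreducible components of $\kp$ are in bijection with the maximal
types}. Each $p$ is the genus of infinitely many components, of unbounded
dimension. In characteristic $0$, a component is generically non-reduced as
soon as its graph has an edge.

Irreducible components made of non-reduced curves were classified for space
curves of degree 3 by Nollet \cite{No}, and of degree 4 by Nollet and
Schlesinger \cite{NS}. Example \ref{exdouble} recovers the dimension of one of
them. We know of no earlier classification for planar curves of arbitrary
multiplicities.

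\subsection{Smoothing and reducible deformations}

Smoothing results are known for special classes of non-reduced curves.
Rational ribbons were treated by Fong \cite{Fo}. Gonz\'alez \cite{Go} proved
that a ribbon of genus at least 3 on $C$, with conormal bundle $L$, is
smoothable if $L$ is the trace zero module of a smooth irreducible double cover
of $C$. His method was extended to ropes in \cite{GGP}. In characteristic 0,
Winters \cite{Wi} constructed, for each numerical type of fibre, some curve of
this type which is a fibre of a smooth fibred surface.

Dr\'ezet asked which primitive multiple curves $nC$ have a {\em maximal
reducible deformation}, that is, a deformation to nodal curves with $n$ smooth
components. He answered this for $\deg(L)=0$ in \cite{Dr2}. In \cite{Dr3},
which is the starting point of this work, he constructed such deformations for
the ribbons such that $L^{-1}$ has a section with simple zeros.

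We show (theorem \ref{smooth}) that {\em a planar curve $X$ and all its small
deformations are smoothable if and only if}
\[\nu(X)\ >\ \sum_m\nu(D_m)\qquad\text{whenever}\quad X=\sum_mmD_m,\quad
D_m\geq0,\quad D_1\neq X\ .\]
This holds if $X$ is numerically connected and $X-K$ has non-negative degree on
the multiple components (corollary \ref{adjoint}). In particular every canonical or pluricanonical curve on a minimal surface
of general type is a limit of smooth curves, even when it does not move on the
surface.

This criterion is a special case of theorem \ref{main}, which concerns the
deformations of $X$ that follow any prescribed splitting $X=\sum a_jE_j$.
Another special case gives deformations of $X$ to nodal curves with $\sum m_i$
smooth components (corollary \ref{maxred}).

When the above inequalities fail, $X$ lies on a component of $\kp$ whose
general member is not smoothable. The curve $X$ itself may still be smoothable
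(remark \ref{limit}), and we do not determine when this happens.

\subsection{Connectedness}

Bozlee \cite{Bo1}, \cite{Bo2} proved that the stack of reduced connected curves
of given genus is connected, although it has non-smoothable components. We
prove that the stack of planar curves of genus $p$ is connected, for every
integer $p$ (theorem \ref{conn}). Thus any planar curve is joined to a smooth
one by a chain of flat families of planar curves.

\subsection{Method}

The deformations in \cite{Dr3} are built from explicit cocycles. We obtain ours
by comparing dimensions. The curves endowed with a decomposition
$X=\sum a_jE_j$ form a stack which is finite over $\kp$. Obstruction theory
gives a lower bound for its dimension at every point, and this bound is exact
where $\sum E_j$ is reduced. Since these stacks are finite over one another,
the two facts determine all their dimensions.

Mumford \cite{Mu} used a dimension count to find non-smoothable reduced curves.
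The comparison of $\nu(X)$ with $\sum\nu(E_j)$ is familiar from Taubes' study
of pseudo-holomorphic curves \cite{Ta}. Our inequalities have the same form as
those of Crawley-Boevey \cite{CB} for representations of preprojective
algebras. No result of these three papers is used below.

\medskip

{\bf Notations:} $\ki_{Y,Z}$, or $\ki_Y$, is the ideal sheaf of $Y$ in $Z$. If
$Y\subset\P_r$, then $N_Y$ is its normal sheaf, and $T$ is the tangent bundle
of $\P_r$. Points of parameter spaces are $\kk$-points. A planar curve is {\em
smoothable} if it lies in the closure in $\kp$ of the set of smooth (possibly
disconnected) curves. Equivalently, it is a fibre of a flat family over a
smooth curve whose other fibres are smooth.

\section{Preliminaries}

\subsection{Families of planar curves}

A nonempty projective scheme is a planar curve if and only if it is
Cohen-Macaulay of pure dimension 1 and its tangent spaces have dimension at
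most 2. These conditions are open in flat proper families. So $\kp$ is an open
substack of the stack of all curves, which is algebraic and locally of finite
type (\cite{Ha}, theorem 1.1).

\begin{para}\label{chart} {\em Charts --}
A {\em chart} is the open subscheme $H$ of a Hilbert scheme of $\P_r$,
$r\geq2$, which parametrizes the planar curves $X$ with a fixed Hilbert
polynomial and with $H^1(\ko_X(1))=0$. It is of finite type, and the charts
cover $\kp$. For $X\in H$, the Euler sequence gives $H^1(T_{|X})=0$. This group
contains the obstructions to extending the embedding to a deformation of $X$.
Hence $H\to\kp$ is smooth, of relative dimension $\chi(T_{|X})$.

The bundles $N_X$ and $T_{|X}$ have ranks $r-1$ and $r$. Their determinants
differ by $\omega_X$, which has degree $2p-2$. By Riemann-Roch,
\begin{equation}\label{rr}
\chi(N_X)-\chi(T_{|X})\ =\ 3p-3\ .
\end{equation}
\end{para}

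\begin{para}\label{sub} {\em Local surfaces and subcurves --}
Let $\kx\subset\P_r\times B$ be a family of planar curves, with $B$ noetherian.
Near any point of $\kx$ there are $r-2$ sections of $\ki_\kx$ with independent
relative differentials. They define a scheme $\ks\supset\kx$, smooth of
relative dimension 2 over $B$. We call it a {\em local surface}.

A {\em subcurve} of $X=\sum m_iC_i$ is a closed subscheme without isolated or
embedded points. It is a divisor on every local surface. So subcurves
correspond to the cycles $\sum k_iC_i$ with $0\leq k_i\leq m_i$. A {\em family
of subcurves} $\ke\subset\kx$ is a closed subscheme, flat over $B$, whose
geometric fibres are subcurves. It is a relative Cartier divisor on every local
surface $\ks$.

If $F$ and $f$ are equations of $\kx$ and $\ke$ on $\ks$, the annihilator of
$\ki_{\ke,\kx}$ is generated by $F/f$. So this annihilator defines a family of
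subcurves $\kx-\ke$, whose formation commutes with base change. Consequently a
relation $\kx=\sum a_j\ke_j$ between divisors on $\ks$ does not depend on
$\ks$. It means that the $\ke_j$ can be subtracted successively from $\kx$,
each $a_j$ times, and that the last residual scheme is empty. If it holds, the
sums $\sum k_j\ke_j$ with $0\leq k_j\leq a_j$ are well defined families of
subcurves.
\end{para}

\subsection{Extensions of planar curves}

The following construction is a version of Ferrand's doubling \cite{Fe}. For
primitive multiple curves see also \cite{BE}, \cite{Dr1}, \cite{ABL}.

Let $\kx\subset\P_r\times B$ be a family of planar curves, with $B$ affine of
finite type. Its cotangent complex over $B$ is
$\LL=[N_\kx^*\to T^*_{|\kx}]$. Let $T^1_\kx$ be the cokernel of
$T_{|\kx}\to N_\kx$. If $F$ is an equation of $\kx$ on a local surface with
\'etale coordinates $u,v$, then locally $T^1_\kx\simeq\ko_\kx/(F_u,F_v)$.

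Let $\ke\subset\kx$ be a family of subcurves and $M$ a line bundle on $\ke$.
The $B$-schemes $\ky\supset\kx$ in which $\kx$ has ideal $M$, of square zero,
are classified by $\Ext^1(\LL,M)$ (\cite{Il}, III.1.2). We call them {\em
extensions of $\kx$ by $M$}. There is a natural map
\[\lambda:\Ext^1(\LL,M)\longrightarrow H^0(T^1_\kx\otimes M)\ .\]

\begin{lemma}\label{ext}
{\bf 1 --} The map $\lambda$ is surjective.

{\bf 2 --} The extension $\ky$ of class $e$ is a family of planar curves if and
only if $\lambda(e)$ generates $T^1_\kx\otimes M$. In this case
$\ky=\kx+\ke$.
\end{lemma}

\begin{proof}
The cokernel of $\lambda$ embeds in $H^2(\HHom(\Omega_{\kx/B},M))$. This group
is zero, because $B$ is affine and the fibres have dimension 1. This proves 1-.

Since $\ko_\ky$ is an extension of $\ko_\kx$ by $M$, it is flat over $B$, with
Cohen-Macaulay fibres of pure dimension 1. So it remains to examine the tangent
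spaces of a fibre $Y\supset X\supset E$, at a point $x$. If $x\notin E$, or if
$X$ is smooth at $x$, then $(T^1_X\otimes M)_x=0$ and $\dim T_xY\leq2$.

Otherwise $\dim T_xX=2$, and $F_u$, $F_v$ vanish at $x$. Let $S$ be a local
surface, and lift $\ko_{S,x}\to\ko_{X,x}$ to $\phi:\ko_{S,x}\to\ko_{Y,x}$. Then
$\lambda(e)$ is the class of $\phi(F)\in M_x$. By Nakayama's lemma,
$\dim T_xY=2$ if and only if $\phi$ is surjective. Since
$\phi^{-1}(M_x)=(F)$, this means that $\phi(F)$ generates $M_x$, or
equivalently $M_x/(F_u,F_v)M_x$.

Finally the annihilator of $M$ in $\ko_\ky$ is the ideal of $\ke$, so
$\ky-\kx=\ke$.
\end{proof}

\begin{corollary}\label{double}
Every planar curve $X$ is a subcurve of a planar curve of the form $2X$.
\end{corollary}

\begin{proof}
The sheaf $T^1_X$ is locally cyclic, so it is a line bundle on a closed
subscheme $\Sigma\subset X$. The map $\ko_X^*\to\ko_\Sigma^*$ is surjective,
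and the $H^2$ of its kernel vanishes. Hence $\Pic(X)\to\Pic(\Sigma)$ is
surjective, and there is $M\in\Pic(X)$ with
$T^1_X\otimes M\simeq\ko_\Sigma$. Apply lemma \ref{ext} with $\ke=X$.
\end{proof}

We call such a curve $2X$ a {\em doubling} of $X$. By embedding $2X$ with a
sufficiently ample line bundle, we can always realize $X$ as a point of a chart
in such a way that the embedding extends to $2X$.

\subsection{Intersection numbers}\label{inter}

Fix a doubling of $X=\sum m_iC_i$. For a subcurve $E\subset X$ let
$\ko_X(-E)=\ki_{E,2X}\otimes\ko_X$. On a local surface of $2X$, where $X$ and
$E$ have equations $F$ and $f$, this sheaf is $(f)/(fF)$. So it is a line bundle
on $X$, and sums of subcurves correspond to tensor products. Put
\[C_i\cdot C_j=\deg\ko_X(C_i)_{|C_j}\ ,\qquad K\cdot C_i=2p(C_i)-2-C_i^2\ ,\]
and extend these products by linearity.

If $i\neq j$, then $C_i\cdot C_j$ is the length of $C_i\cap C_j$. If
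$m_i\geq2$, then $-C_i^2$ is the degree of the line bundle
$\ki_{C_i,X}/\ki_{C_i,X}^2$. So only the numbers $C_i^2$ with $m_i=1$ depend on
the doubling. The exact sequences
\[0\longrightarrow\ko_X(-E)_{|C_i}\longrightarrow\ko_{E+C_i}\longrightarrow
\ko_E\longrightarrow0\]
give by induction, for every subcurve $E$,
\begin{equation}\label{adj}
\chi(\ko_E)=-\tfrac12E\cdot(E+K)\ ,\qquad
\chi(\ko_E(E))=\tfrac12E\cdot(E-K)=\nu(E)\ .
\end{equation}
Note that $\nu(E+E')=\nu(E)+\nu(E')+E\cdot E'$.

If $X=\sum a_jE_j$, with $a_j\geq1$ and $E_j\geq0$, then
$\sum\nu(E_j)-\nu(X)$ does not depend on the doubling. Indeed, a component
$C_i$ with $m_i=1$ occurs exactly once in $\sum E_j$, so a change of $C_i^2$
affects $\sum\nu(E_j)$ and $\nu(X)$ by the same amount.

\section{Deformations of decompositions}

\subsection{The stack of decompositions}

Let $\ba=(a_1,\ldots,a_q)$ be a sequence of positive integers. A {\em
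decomposition} $\sigma$ of a planar curve $X$, with coefficients $\ba$, is a
sequence of nonempty subcurves $E_1,\ldots,E_q$, its {\em parts}, such that
$X=\sum a_jE_j$. The parts may be non-reduced, have common components, or
coincide. We put
\[\nu(\sigma)\ =\ \nu(E_1)+\cdots+\nu(E_q)\ .\]
We say that $\sigma$ is {\em square-free} if $\sum E_j$ is reduced. It is {\em
transverse} if moreover the $E_j$ are smooth and $\sum E_j$ is nodal.

Families of decompositions make sense by \ref{sub}. Let $\kd_\ba$ be the stack
of planar curves endowed with a decomposition with coefficients $\ba$. When a
chart $H$ is given, we write $D_\ba=\kd_\ba\times_\kp H$. The square-free
decompositions form an open subset of $\kd_\ba$, and so do the transverse ones.

\begin{remark}\label{const}
The genera of the parts, the numbers $E_j\cdot E_l$ for $j\neq l$, and the
numbers $E_j^2$ for $a_j\geq2$ are locally constant on $\kd_\ba$. This follows
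from \eqref{adj} and the flatness of $\ke_j$, $\ke_j+\ke_l$ and $2\ke_j$.
\end{remark}

\begin{proposition}\label{finite}
The morphism $\kd_\ba\to\kp$ is representable and finite.
\end{proposition}

\begin{proof}
Let $\kx\subset\P_r\times B$ be a family of planar curves, with $B$ of finite
type. The nonempty subcurves form an open subscheme of the Hilbert scheme of
$\kx/B$. The inclusion of one flat family in another is a closed condition on
the base, and the emptiness of a flat projective family is an open and closed
condition. So by \ref{sub} the decompositions form a locally closed subscheme
of a product of relative Hilbert schemes. Its fibres over $B$ are finite.

To see that it is of finite type, we show that the subcurves of the fibres have
finitely many Hilbert polynomials. By noetherian induction it is enough to do
so over some dense open subset of $B$, with $B$ integral. Spreading out the
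components of the geometric generic fibre, we get a dominant morphism of finite
type $B'\to B$ over which $\kx=\sum m_i\kc_i$, the $\kc_i$ being flat with
geometrically integral fibres. Every subcurve of a fibre over $B'$ is then a
fibre of one of the finitely many flat families $\sum k_i\kc_i$.

It remains to check the valuative criterion of properness. Let the base be a
discrete valuation ring, let $\sum a_jE_j$ be a decomposition of the generic
fibre, and let $\ke_j$ be the schematic closure of $E_j$. A local surface $\ks$
is now a regular scheme. So $\ke_j$ is a Cartier divisor on it, flat over the
base. The divisors $\kx$ and $\sum a_j\ke_j$ agree on the generic fibre of
$\ks$ and have no vertical component. Hence they are equal.
\end{proof}

\subsection{Infinitesimal deformations}

We fix a chart $H$ and a point $\sigma$ of $D_\ba$, given by
$X=\sum a_jE_j\subset\P_r$.

\begin{para}\label{normal} {\em The normal sheaf of a decomposition --}
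Near a point of $X$, choose equations $z=(z_1,\ldots,z_{r-2})$ of a local
surface, and functions $f_j$ on $\P_r$ which define the $E_j$ on it. Then
\begin{equation}\label{eqs}
\ki_X=(z,F)\ ,\qquad\ki_{E_j}=(z,f_j)\ ,\qquad F=\prod_jf_j^{a_j}\ .
\end{equation}
Every family of decompositions has locally this form. Consider such a family
over a ring $A$, and a surjection $A'\to A$ with nilpotent kernel. Any liftings
$z'$, $f'_j$ of $z$, $f_j$ define by \eqref{eqs} a lifting of the family to
$A'$. It is flat because the equations are regular sequences on the fibres.
Conversely, every lifting $\kx'=\sum a_j\ke'_j$ is locally of this form: lift
$z$ to $\ki_{\kx'}$ and $f_j$ to $\ki_{\ke'_j}$, and apply \ref{sub} to the
local surface $z'=0$.

Let $N_\sigma\subset N_X\oplus\bigoplus_jN_{E_j}$ be the sheaf of first order
deformations of $\sigma$. The equations $z+\epsilon h$, $f_j+\epsilon\gamma_j$
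give the section with components
\[\Big(z\mapsto h,\ F\mapsto\sum_ja_j\gamma_jF/f_j\Big)\in N_X\ ,\qquad
\big(z\mapsto h,\ f_j\mapsto\gamma_j\big)\in N_{E_j}\ .\]
This section depends only on the classes of $h$ modulo $\ki_X$ and of
$\gamma_j$ modulo $\ki_{E_j}$, and it determines them. So $N_\sigma$ is a
coherent sheaf on $X$, and $(h,\gamma)$ gives a local isomorphism
\begin{equation}\label{loc}
N_\sigma\ \simeq\ \ko_X^{\,r-2}\oplus\bigoplus_j\ko_{E_j}\ .
\end{equation}
\end{para}

\begin{proposition}\label{obs}
{\bf 1 --} The tangent space of $D_\ba$ at $\sigma$ is $H^0(N_\sigma)$. Its
completed local ring is the quotient of a power series ring in $h^0(N_\sigma)$
variables by an ideal with at most $h^1(N_\sigma)$ generators. In particular
every irreducible component of $D_\ba$ through $\sigma$ has dimension at least
$\chi(N_\sigma)$.

{\bf 2 --} The function $\sigma\mapsto\chi(N_\sigma)$ is locally constant on
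$D_\ba$.

{\bf 3 --} If the embedding of $X$ extends to a doubling, then
$\chi(N_\sigma)=\chi(N_X)+\nu(\sigma)-\nu(X)$.

{\bf 4 --} If $\sigma$ is square-free, then $D_\ba$ is smooth at $\sigma$, of
dimension $\chi(N_\sigma)$.
\end{proposition}

\begin{proof}
Let $A'\to A$ be a small extension of local Artin $\kk$-algebras, with kernel
$J$. By \ref{normal}, a deformation of $\sigma$ over $A$ lifts to $A'$ locally
on $X$, and its local liftings form a torsor under $N_\sigma\otimes J$. The
class of this torsor in $H^1(N_\sigma)\otimes J$ is functorial, and it vanishes
if and only if there is a global lifting. Assertion 1- is the standard
consequence of such an obstruction theory (\cite{FG}, 6.2).

The construction of \ref{normal} applies to the universal family over $D_\ba$.
By \eqref{loc} it gives a coherent sheaf, flat over $D_\ba$, whose restrictions
to the fibres are the $N_\sigma$. This proves 2-.

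For 3-, take the equations $z$ in $\ki_{2X}$, so that $\ki_{2X}=(z,F^2)$. Then
$\ki_{2X}/\ki_X^2$ is the subbundle of $\ki_X/\ki_X^2$ generated by $z$. Let
$V$ be its dual. The restriction $N_X\to V$ is surjective, with kernel
$\HHom(\ki_X/\ki_{2X},\ko_X)=\ko_X(X)$. The composite $N_\sigma\to N_X\to V$ is
locally $(h,\gamma)\mapsto h$, so it is surjective too. Its kernel projects
isomorphically onto
\[\bigoplus_j\HHom(\ki_{E_j}/\ki_{2X},\ko_{E_j})\ =\
\bigoplus_j\ko_{E_j}(E_j)\ \subset\ \bigoplus_jN_{E_j}\ .\]
Now 3- follows from \eqref{adj}.

A vector field $w$ on $\P_r$ gives the section $h=w(z)$, $\gamma_j=w(f_j)$ of
$N_\sigma$. With the Euler sequence, this defines a morphism
\begin{equation}\label{euler}
\ko_X(1)^{r+1}\longrightarrow T_{|X}\longrightarrow N_\sigma\ .
\end{equation}
Suppose that $\sigma$ is square-free. A smooth point of $X_{red}$ lies on only
one $E_j$, and $dz_1,\ldots,dz_{r-2},df_j$ are independent there. So the
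cokernel of \eqref{euler} has finite support. Since $H^1(\ko_X(1))=0$, we get
$H^1(N_\sigma)=0$, and 4- follows from 1-.
\end{proof}

\begin{proposition}\label{trans}
The transverse decompositions are dense in the open subset of square-free
decompositions of $\kd_\ba$.
\end{proposition}

\begin{proof}
Let $\sigma$ be square-free. We choose the embedding of $X$ so that
$H^1(\mm_x^2\ko_X(1))=0$ for each of the finitely many singular points $x$ of
$X_{red}$. Then \eqref{euler} gives $H^1(\mm_x^2N_\sigma)=0$, so
$H^0(N_\sigma)\to N_\sigma/\mm_x^2N_\sigma$ is surjective.

Let $B$ be a smooth connected neighbourhood of $\sigma$ in $D_\ba$, with local
coordinates $t$, and let $\kx=\sum a_j\ke_j$ be the universal family. Take
formal coordinates $(u,v,z)$ of $\P_r$ at $x$ such that $z=0$ is a local
surface of $X$. Formally at $x$, a local surface $\ks$ of $\kx$ extending it is
a graph $z=\zeta(t,u,v)$, and $\ke_j$ is defined on $\ks$ by a series
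$f_j(t,u,v)$. For $\xi\in T_\sigma B=H^0(N_\sigma)$ we have
$\gamma_j=\partial_\xi f_j$. By \eqref{loc} and the above surjectivity, the
$\partial_\xi f_j$ can be prescribed independently modulo $(f_j)+(u,v)^2$.

The decomposition fails to be transverse along closed subsets of $\kx$ of three
kinds. Their equations in $\ks$ are, for distinct indices $i,j,l$,
\begin{enumerate}
\item[(a)] $f_j=\partial_uf_j=\partial_vf_j=0$,
\item[(b)] $f_i=f_j=f_l=0$,
\item[(c)] $f_i=f_j=df_i\wedge df_j=0$,
\end{enumerate}
where $d$ is taken in the variables $u,v$. If $x$ satisfies (a) or (b), the
derivatives of the three equations with respect to $t$ are independent at $x$.
The same holds for (c) if $E_i$ and $E_j$ are smooth at $x$, because the
derivative of the last equation is
$d\gamma_i\wedge df_j+df_i\wedge d\gamma_j$. In these cases the subset has
dimension $\dim\ks-3=\dim B-1$ at $x$.

Since $\kx\to B$ is proper, the images of (a) and (b) are nowhere dense near
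$\sigma$. So it is enough to treat the points $\sigma$ over which (a) and (b)
are empty. Near such a point the image of (c) is nowhere dense too.
\end{proof}

\subsection{Dimension of the stack of decompositions}

\begin{para}\label{refi} {\em Refinements --}
Let $\sigma$ be a decomposition $X=\sum a_jE_j$. A {\em refinement} of $\sigma$
consists of nonempty subcurves $G_\alpha$ and a matrix $b=(b_{j\alpha})$ of
non-negative integers, with no zero column, such that
\[E_j\ =\ \sum_\alpha b_{j\alpha}G_\alpha\qquad\text{for all }j\ .\]
It gives a decomposition $\rho$ of $X$, with parts $G_\alpha$ and coefficients
$c_\alpha=\sum_ja_jb_{j\alpha}$. We say that $b$, or $\rho$, is {\em
degenerate} if some column of $b$ has sum at least 2. In this case $\sigma$ is
not square-free.

Every $\sigma$ has a square-free refinement whose matrix has distinct columns.
To obtain it, group the components of $X_{red}$ according to their vectors of
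multiplicities in $E_1,\ldots,E_q$. This refinement is degenerate if $\sigma$
is not square-free.
\end{para}

\begin{theorem}\label{main}
Let $\sigma$ be a decomposition, with coefficients $\ba$, of a planar curve $X$
of genus $p$.

{\bf 1 --} We have
\[\dim_\sigma\kd_\ba\ =\ 3p-3+\max_\rho\big(\nu(\rho)-\nu(X)\big)\ ,\]
where $\rho$ runs over the refinements of $\sigma$.

{\bf 2 --} If $\sigma$ is not square-free, the dimension at $\sigma$ of the set
of decompositions that are not square-free is given by the same formula, with
$\rho$ running over the degenerate refinements.

{\bf 3 --} The transverse decompositions are dense in a neighbourhood of
$\sigma$ if and only if $\nu(\rho)<\nu(\sigma)$ for every degenerate refinement
$\rho$. In this case $\kd_\ba$ is a reduced local complete intersection at
$\sigma$, of dimension $3p-3+\nu(\sigma)-\nu(X)$.

In all three statements it is enough to consider the refinements whose matrix
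has distinct columns.
\end{theorem}

\begin{proof}
Choose a chart $H$ containing $X$, in such a way that the embedding extends to
a doubling. By proposition \ref{obs}, 3- and \eqref{rr}, every decomposition
$\rho$ of $X$ satisfies
\[\chi(N_\rho)-\chi(T_{|X})\ =\ 3p-3+\nu(\rho)-\nu(X)\ .\]
Let $Z\subset D_\ba$ be the closed set of decompositions that are not
square-free. For 1- and 2- we must show that $\dim_\sigma D_\ba$ (resp.
$\dim_\sigma Z$) is the maximum of $\chi(N_\rho)$ over the refinements (resp.
the degenerate refinements) of $\sigma$.

A matrix $b$ as in \ref{refi} defines a morphism over $H$
\[\mu_b:D_\bc\longrightarrow D_\ba\ ,\qquad(G_\alpha)_\alpha\longmapsto
\Big(\sum_\alpha b_{j\alpha}G_\alpha\Big)_j\ .\]
It is finite, because both schemes are finite over $H$. If $b$ is degenerate,
its image is contained in $Z$. The refinements of $\sigma$ with matrix $b$ are
the points of $\mu_b^{-1}(\sigma)$.

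Let $\rho$ be such a point. By proposition \ref{obs}, 1-, an irreducible
component of $D_\bc$ through $\rho$ has dimension at least $\chi(N_\rho)$. Its
image contains $\sigma$ and has the same dimension. This gives the lower bounds
in 1- and 2-.

Conversely, let $V$ be an irreducible component of $D_\ba$ (resp. of $Z$)
through $\sigma$. By \ref{refi}, each point of $V$ is the image by some $\mu_b$
of a square-free decomposition, where $b$ has distinct columns (resp. has
distinct columns and is degenerate). The size and the entries of $b$ are
bounded by the degree of the curves of $H$, so only finitely many matrices
occur. Since $V$ is irreducible, there are one such matrix $b$ and one
irreducible component $W$ of $D_\bc$, containing a square-free point $\rho'$,
such that $V$ lies in the closed set $\mu_b(W)$. In particular $W$ contains a
refinement $\rho$ of $\sigma$. By proposition \ref{obs}, 4- and 2-,
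\[\dim V\ \leq\ \dim W\ =\ \chi(N_{\rho'})\ =\ \chi(N_\rho)\ .\]
This proves 1- and 2-, and shows that the maxima are attained by matrices with
distinct columns.

If $\sigma$ is square-free it has no degenerate refinement, and 3- follows from
propositions \ref{obs} and \ref{trans}. Suppose that $\sigma\in Z$. By 2-, the
inequalities of 3- mean that $\dim_\sigma Z<\chi(N_\sigma)$. If this holds, no
irreducible component of $D_\ba$ through $\sigma$ lies in $Z$, by proposition
\ref{obs}, 1-. So the transverse decompositions are dense near $\sigma$, by
proposition \ref{trans}.

Conversely, suppose that they are dense near $\sigma$. By proposition
\ref{obs}, 4- and 2-, every component of $D_\ba$ through $\sigma$ is
generically smooth of dimension $\chi(N_\sigma)$. None of them lies in $Z$, so
$\dim_\sigma Z<\chi(N_\sigma)$. Moreover $D_\ba$ is a complete intersection at
$\sigma$, by proposition \ref{obs}, 1-. Being generically reduced, it is
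reduced at $\sigma$.
\end{proof}

\section{Smoothing and reducible deformations}

\subsection{Smoothing of planar curves}

Take the decomposition of $X$ with the single part $X$. Then $\kd_\ba=\kp$, and
the transverse decompositions are the smooth curves. The refinements with
distinct columns are the expressions $X=\sum mD_m$, in which the terms $D_m=0$
are omitted. They are degenerate unless $D_1=X$. So theorem \ref{main} gives

\begin{theorem}\label{smooth}
Let $X$ be a planar curve of genus $p$. Consider all the expressions
$X=\sum_{m\geq1}mD_m$ with $D_m\geq0$.

{\bf 1 --} We have \
$\dim_X\kp=3p-3+\max\big(\sum_m\nu(D_m)-\nu(X)\big)$.

{\bf 2 --} All the curves in some neighbourhood of $X$ in $\kp$ are smoothable
if and only if $\nu(X)>\sum_m\nu(D_m)$ whenever $D_1\neq X$. In this case $\kp$
is a reduced local complete intersection of dimension $3p-3$ at $X$.
\end{theorem}

\begin{remark}\label{hilb}
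Let $X\subset\P_r$ be a planar curve with $H^1(\ko_X(1))=0$. By \ref{chart},
the dimension at $X$ of the Hilbert scheme of $\P_r$ is
\[(r+1)\deg(X)+(r-3)(1-p)+\max\Big(\sum_m\nu(D_m)-\nu(X)\Big)\ ,\]
and under the condition of 2- the curve $X$ is smoothable in $\P_r$.
\end{remark}

Recall that $X$ is {\em numerically connected} if $D\cdot(X-D)>0$ for every
subcurve $D$ other than $0$ and $X$.

\begin{corollary}\label{adjoint}
Let $X$ be a numerically connected planar curve such that $(X-K)\cdot C\geq0$
for each multiple component $C$. Then $X$ is smoothable. In particular, if $S$
is a smooth minimal surface of general type and $n\geq1$, every curve in
$|nK_S|$ is smoothable.
\end{corollary}

\begin{proof}
Let $X=\sum mD_m$ with $D_1\neq X$, and let $R=\sum(m-1)D_m$. Since
$\sum D_m=X-R$, we have
\[2\Big(\nu(X)-\sum_m\nu(D_m)\Big)\ =\ R\cdot(X-K)+\sum_mD_m\cdot(X-D_m)\ .\]
The first term is non-negative, because $R$ is supported on the multiple
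components. The second is positive, because no $D_m$ is equal to $X$. So
theorem \ref{smooth} applies.

If $X\in|nK_S|$, then $X-K_S$ is nef. Moreover $X$ is nef and big, hence
numerically connected by the Hodge index theorem (\cite{Ra}).
\end{proof}

\subsection{Maximal reducible deformations}

\begin{corollary}\label{maxred}
Let $X=\sum m_iC_i$ be a planar curve such that $C_i^2\geq p(C_i)$ whenever
$m_i\geq2$, and let $n=\sum m_i$. Then there is a family of planar curves
$\kx=\ke_1+\cdots+\ke_n$ over a smooth pointed curve $(B,0)$ such that
\begin{enumerate}
\item[--] $\kx_0=X$, and $C_i$ is the special fibre of exactly $m_i$ of the
families $\ke_j$;
\item[--] for $t\neq0$, the curve $\kx_t$ is nodal and the $\ke_{j,t}$ are
smooth and irreducible.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\sigma$ be the decomposition with all coefficients 1 in which $C_i$ occurs
$m_i$ times as a part. In a refinement $\rho$, the parts are again the $C_i$,
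each occurring $k_i\leq m_i$ times, and $\rho$ is degenerate if and only if
$k_i<m_i$ for some $i$. In this case
\[\nu(\sigma)-\nu(\rho)\ =\ \sum_i(m_i-k_i)\big(C_i^2+1-p(C_i)\big)\ >\ 0\ .\]
By theorem \ref{main}, there is a smooth pointed curve mapping to $D_\ba$, with
$0$ sent to $\sigma$ and the other points to transverse decompositions. Near
$0$ the $\ke_{j,t}$ are connected, by semicontinuity of $h^0(\ko)$.
\end{proof}

If $X$ is a primitive multiple curve, this family is a maximal reducible
deformation in the sense of \cite{Dr2}, \cite{Dr3}.

\section{The components of the stack of planar curves}

\subsection{Curves of a given type}

A {\em type} $\tau$ is a nonempty finite graph without loops, possibly with
multiple edges and possibly disconnected. Each vertex $i$ carries a genus
$g_i\geq0$, a multiplicity $m_i\geq1$ and, if $m_i\geq2$, an integer $d_i$. A
planar curve $X=\sum m_iC_i$ is {\em of type $\tau$} if
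\begin{enumerate}
\item[--] $C_i$ is smooth of genus $g_i$, and $C_i^2=d_i$ when $m_i\geq2$;
\item[--] $X_{red}$ is nodal, and its dual graph is the graph of $\tau$.
\end{enumerate}
The type determines the genus $p$ and the numbers $\nu(\rho)-\nu(X)$, for all
decompositions $\rho$ of $X$.

Let $\kd_\tau\subset\kd_{(m_1,\ldots,m_s)}$ be the set of decompositions
$\sum m_iC_i$ of this form. It is open by remark \ref{const}. By proposition
\ref{obs} and \eqref{rr}, it is smooth of dimension
\begin{equation}\label{dimtype}
3p-3+\sum_i\nu(C_i)-\nu(X)\ .
\end{equation}

\begin{proposition}\label{irr}
For every type $\tau$, the stack $\kd_\tau$ is nonempty and irreducible.
\end{proposition}

\begin{proof}
Since $\kd_\tau$ is smooth, it is enough to show that it is nonempty and
connected. We use induction on $\sum(m_i-1)$. If all the $m_i$ are 1, the
curves of type $\tau$ are obtained by gluing smooth pointed curves. The result
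then follows from the irreducibility of the moduli of smooth curves \cite{DM}.

Suppose that $m_1\geq2$. Let $\tau'$ be obtained from $\tau$ by lowering $m_1$
by one, and forgetting $d_1$ if $m_1=2$. If $X$ has type $\tau$, then
$X'=X-C_1$ has type $\tau'$. Moreover $X$ is an extension of $X'$ by a line
bundle $M$ on $C_1$, of degree
\[\ell\ =\ -(m_1-1)d_1-\sum_{j>1}m_j\,C_1\cdot C_j\ .\]
We define a stack $\kb$ of pairs $(X',M)$ as follows.
\begin{enumerate}
\item[--] Suppose that $m_1\geq3$. The partial derivatives of an equation of
$X'$ vanish on $C_1$, so $T^1_{X'}\otimes\ko_{C_1}$ is a line bundle, also in
families. By lemma \ref{ext}, $M$ must be its dual. We take $\kb=\kd_{\tau'}$,
with this $M$.
\item[--] Suppose that $m_1=2$. We take for $\kb$ the stack of all pairs
$(X',M)$ with $X'\in\kd_{\tau'}$ and $\deg(M)=\ell$. It is smooth over
$\kd_{\tau'}$, with connected fibres. In a family, $T^1_{\kx'}\otimes M$ is
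locally cyclic and its support is finite over the base.
\end{enumerate}
In both cases $\kb$ is nonempty and connected, and $T^1_{\kx'}\otimes M$ has a
generator locally on the base. The curves of type $\tau$ are exactly the planar
extensions of $X'$ by $M$, for $(X',M)\in\kb$.

For a fixed pair $(X',M)$, lemma \ref{ext} shows that these extensions are
parametrized by a nonempty open subset of the vector space $\Ext^1(\LL,M)$. So
they all lie in one connected component $\kappa(X',M)$ of $\kd_\tau$. Every
point of $\kb$ has a connected affine neighbourhood $B\to\kb$, in the smooth
topology, over which $\kx'$ is projective and $T^1_{\kx'}\otimes M$ has a
generator. Lemma \ref{ext} gives a family of planar extensions over $B$, so
$\kappa$ is constant on the image of $B$. Hence $\kappa$ is constant on $\kb$,
and $\kd_\tau$ is connected.
\end{proof}

\subsection{Irreducible components}

Let $\kp_\tau\subset\kp$ be the set of curves of type $\tau$, that is, the
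image of $\kd_\tau$. By propositions \ref{finite} and \ref{irr}, it is
irreducible, constructible in each chart, and of dimension \eqref{dimtype}.
Recall that $\tau$ is {\em maximal} if $\sum_i\nu(C_i)\geq\sum_m\nu(D_m)$ for
every expression $\sum m_iC_i=\sum mD_m$ with $D_m\geq0$.

\begin{theorem}\label{comp}
{\bf 1 --} The map $\tau\mapsto\overline{\kp_\tau}$ is a bijection from the set
of isomorphism classes of maximal types to the set of irreducible components of
$\kp$. The dimension of $\overline{\kp_\tau}$ is \eqref{dimtype}.

{\bf 2 --} If $\tau$ is maximal and has a vertex of multiplicity at least 2, a
general curve of type $\tau$ is not smoothable.

{\bf 3 --} If $\tau$ is maximal and has an edge, and if $\kk$ has
characteristic 0, then $\kp$ is generically non-reduced along
$\overline{\kp_\tau}$.
\end{theorem}

\begin{proof}
For any planar curve the decomposition $\sum m_iC_i$ is square-free. So the
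union of the $\kp_\tau$ is dense in $\kp$, by proposition \ref{trans}. Only
finitely many types occur in a chart, by proposition \ref{finite} and remark
\ref{const}. Hence every irreducible component of $\kp$ is the closure of some
$\kp_\tau$. Non-isomorphic types give disjoint constructible sets, so their
closures are distinct.

Let $X\in\kp_\tau$. Comparing theorem \ref{smooth}, 1- with \eqref{dimtype},
we see that $\tau$ is maximal if and only if $\dim_X\kp\leq\dim\kp_\tau$. If
this holds, $\overline{\kp_\tau}$ is an irreducible component. Conversely, if
$\overline{\kp_\tau}$ is a component, a general $X\in\kp_\tau$ lies on no other
one, and $\dim_X\kp=\dim\kp_\tau$. This proves 1-, and 2- follows.

To prove 3-, let $X$ be a general curve of type $\tau$ in a chart $H$, and let
$\sigma$ be its decomposition $\sum m_iC_i$. If $H$ were generically reduced
along this component, the tangent map $H^0(N_\sigma)\to H^0(N_X)$ would be
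surjective, by generic smoothness. At a node $x$ of $X_{red}$, the curve $X$
has an equation $u^av^c$ on a local surface, and
\[T^1_{X,x}\ \simeq\ \ko_{X,x}/(u^{a-1}v^c,u^av^{c-1})\ .\]
By \ref{normal}, the image of $N_\sigma$ in $T^1_{X,x}$ is zero. On the other
hand, the class of $u^{a-1}v^{c-1}$ is nonzero and is killed by $\mm_x$. So it
defines a global section of $T^1_X$, supported at $x$. This section lifts to
$H^0(N_X)$, because the kernel of $N_X\to T^1_X$ is a quotient of $T_{|X}$ and
thus has no $H^1$. Hence the tangent map is not surjective.
\end{proof}

In particular the list of components and their dimensions do not depend on the
characteristic.

\begin{example} {\em The graphs that occur --}
Take $D_m=\sum_{m_i=m}C_i$. Then $\sum\nu(D_m)-\sum\nu(C_i)$ is the number of
edges joining vertices of equal multiplicity. So in a maximal type, adjacent
vertices have different multiplicities.

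There is no other restriction on the graph, the $m_i$ and the $d_i$. Indeed, if
$D_m=\sum_ik_{mi}C_i$, the coefficient of $g_i$ in $\sum\nu(D_m)-\sum\nu(C_i)$
is $1-\sum_mk_{mi}\leq0$. It is negative for some multiple component, except
for the expression just considered. So the type is maximal if the genera of the
multiple components are large enough.
\end{example}

\begin{example}\label{exdouble} {\em Multiplicities 1 and 2 --}
Suppose that all the $m_i$ are at most 2, and that each edge joins a vertex of
multiplicity 1 to a vertex of multiplicity 2. Let $v_i$ be the number of edges
at $i$. Replacing a term $C_i$ of $D_2$ by a term $2C_i$ of $D_1$ changes
$\nu(D_1)+\nu(D_2)$ by
\[\nu(2C_i)-\nu(C_i)+2v_i\ =\ 2(d_i+v_i)+1-g_i\ .\]
So the type is maximal if and only if $2(d_i+v_i)\leq g_i-1$ for each double
component. Taking a single vertex, with $g_1\gg0$ and $d_1=p+1-2g_1$, we get
infinitely many components of genus $p$, of unbounded dimension.

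For the planar union of a line and a double line meeting in $\P_3$, the double
component has $g_i=0$, $v_i=1$ and $d_i=p$. The type is maximal for $p\leq-2$,
and remark \ref{hilb} gives the dimension $9-2p$. This agrees with the extremal
component of \cite{No}, which is indeed generically non-reduced \cite{MP}.
\end{example}

\begin{example}\label{exprim} {\em Primitive multiple curves --}
Let $X=nC$ with $n\geq2$, where $C$ is smooth of genus $g$ and $C^2=d$. For all
integers $k,l$ we have
\[\nu(lC)-\nu(kC)\ =\ \tfrac12(l-k)\big((l+k+1)d-2g+2\big)\ .\]
Suppose that $(n+2)d>2g-2$, so that $d\geq0$. If $n=\sum mk_m$ and
$k=\sum k_m<n$, then $\sum\nu(k_mC)\leq\nu(kC)<\nu(nC)$. So $X$ is smoothable.
In the opposite case we have $\nu(kC)\leq\nu(C)\leq0$ for $1\leq k\leq n$, and
the type of $X$ is maximal.
\end{example}

\begin{remark}\label{limit}
A smoothable curve can fail the condition of theorem \ref{smooth}, 2-. Let
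$X=2C_1+2C_2$, where $C_1$ and $C_2$ are smooth and rational, $C_1\cdot C_2=1$,
$C_1^2=2$ and $C_2^2=-3$. Then $\nu(2C_1)+\nu(C_2)=\nu(X)+1$. But proposition
\ref{trans}, applied to $X=2(C_1+C_2)$, shows that $X$ is a limit of ribbons
with $g=0$ and $d=1$. These are smoothable by example \ref{exprim}.
\end{remark}

\subsection{Connected components}

We write $\tau\sim\tau'$ if $\kp_\tau$ and $\kp_{\tau'}$ lie in the same
connected component of $\kp$. A vertex is {\em simple} if it has multiplicity
1, and {\em rational} if it has genus 0.

\begin{lemma}\label{moves}
Each of the following operations changes a type into an equivalent one.

{\bf 1 --} Merge two vertices $i,j$ of the same multiplicity $m$, joined by
$e\geq1$ edges, into one vertex of multiplicity $m$ and genus $g_i+g_j+e-1$.
These $e$ edges disappear, and if $m\geq2$ the new self-intersection is
$d_i+d_j+2e$.

{\bf 2 --} Replace a vertex with $m_i\geq2$ and $d_i\geq g_i$ by $m_i$ simple
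vertices of genus $g_i$, pairwise joined by $d_i$ edges. Each of them receives
a copy of the edges at $i$.

{\bf 3 --} For a vertex with $m_i=m\geq2$ and an integer $e\geq1$, replace
$d_i$ by $d_i-e-2$, and join $i$ by $m$ edges to a new simple vertex of genus
$e\binom m2-m+1$.

{\bf 4 --} Increase the genus of a simple vertex by one, and add an isolated
simple rational vertex.
\end{lemma}

\begin{proof}
We will deform suitable decompositions to transverse ones. Their parts will be
reduced and connected, so they stay connected, and remark \ref{const}
determines the new type. The components $C_l$ that are not mentioned are kept
as parts, with coefficient $m_l$.

For 1-, apply proposition \ref{trans} to the decomposition having $C_i+C_j$ as
a part, with coefficient $m$. For 2-, take $m_i$ parts equal to $C_i$, with
coefficient 1. Since $\nu(C_i)=d_i+1-g_i>0$, theorem \ref{main}, 3- applies, as
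in corollary \ref{maxred}.

For 3-, use 1- backwards to split off from $i$ a rational vertex of
multiplicity $m$ and self-intersection $e$, joined to $i$ by one edge. Apply 2-
to this vertex, and merge the $m$ resulting vertices by 1-.

For 4-, let $A$ be a simple vertex of $\tau$, of genus $g$. Let $\tau(h,d)$ be
obtained from $\tau$ by giving $A$ the genus $h$, and joining it by one edge to
a new rational vertex $R$ of multiplicity 2 and self-intersection $d$. By 2-
and 1- we have $\tau(g,0)\sim\tau$.

Suppose that $d\geq-1$. Using 1- backwards, split $R$ into two rational
vertices $R_1$, $R_2$ joined by one edge, with $R_1$ adjacent to $A$,
$R_1^2=d+2$ and $R_2^2=-4$. Apply 2- to $R_1$, and merge the two resulting
vertices with $A$. We get a simple vertex of genus $h+d+2$, joined to $R_2$ by
two edges. The result depends only on $h+d$. Hence
$\tau(g,0)\sim\tau(g+1,-1)$.

Finally, on a curve of type $\tau(g+1,-1)$, consider the decomposition $\sigma$
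having the parts $A+R$ and $R$, with coefficient 1. Its only degenerate
refinement $\rho$ has instead the parts $A$ and $R$. Since $\nu(R)=0$,
\[\nu(\sigma)-\nu(\rho)\ =\ \nu(A+R)-\nu(A)\ =\ 1\ .\]
So $\sigma$ deforms to a transverse decomposition. The part $A+R$ becomes a
smooth curve of genus $g+1$. The part $R$ becomes a rational curve which meets
no other part, because $(A+R)\cdot R=0$. This is the type described in 4-.
\end{proof}

\begin{theorem}\label{conn}
For every integer $p$, the planar curves of genus $p$ form a connected
component of $\kp$.
\end{theorem}

\begin{proof}
The genus is locally constant and takes every value. Each connected component
of $\kp$ contains some $\kp_\tau$. So we must show that two types of the same
genus are equivalent. We use the operations of lemma \ref{moves}.

Let $i$ be a vertex of multiplicity $m\geq2$. Apply 3- with $e=1$, then apply
4- to the new vertex $\binom m2$ times, and then apply 3- backwards with $e=2$.
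The net effect is to increase $d_i$ by one and to add isolated simple rational
vertices. After repeating this we have $d_i\geq g_i$, and 2- replaces $i$ by
simple vertices. So every type is equivalent to one with only simple vertices
and then, by 1-, to one with no edges.

Such a type is just a list of genera. By 4- and its inverse we can replace two
entries $g,h$ of the list as follows:
\[(g,h)\ \sim\ (g+h,h,\underbrace{0,\ldots,0}_{h})\ \sim\ (g+h,0)\ .\]
So the list is equivalent to one made of an entry $G$ and $n$ further entries
equal to 0. Its genus is $p=G-n$. Since 4- increases both $G$ and $n$ by one,
two such lists of the same genus are equivalent.
\end{proof}

\end{document}
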